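\documentclass{amsart}
\usepackage{latexsym,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Rig}{\mathcal{R}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cd}{cd}

\begin{document}
\title{Rigid subgroups and the dimension of coherent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that a coherent virtually special group has low dimension
  once its abelian subgroups are taken into account. If such a group
  is finitely generated and has rational cohomological dimension $d$,
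  then it contains either $\Z^{d-1}$ or the product of $\Z^{d-3}$ with
  a closed hyperbolic $3$-manifold group. The main step is to show
  that its top homology is carried by subgroups whose first
  $L^2$-Betti number vanishes. As an application we characterize the
  coherent cubulated hyperbolic groups in all dimensions. They are the
  ones whose finitely generated subgroups are all hyperbolic, and also
  the ones which virtually embed in a hyperbolic mapping torus of a
  free product of free and surface groups. In particular, every
  cubulated hyperbolic group of virtual cohomological dimension at
  least four is incoherent.
\end{abstract}

\maketitle

A group is \emph{coherent} when each of its finitely generated
subgroups is finitely presented. The diagram arguments of McCammond
and Wise \cite{MW} and the homological arguments of Jaikin-Zapirain
and Linton \cite{JL} establish coherence for many $2$-dimensional
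groups, but no coherent hyperbolic group of dimension greater than
three has been found. Wise has suggested that coherence is in fact a
low-dimensional phenomenon \cite[\S 3]{Wise}. In this article we
confirm this for cubulated hyperbolic groups and determine the form it
takes for arbitrary virtually special groups. The closest earlier
result is due to Linton \cite[Theorem~1.5]{FLS}, who bounds the
dimension of a cubulated hyperbolic group by three under the
assumption that all of its finitely generated subgroups are
hyperbolic.

We fix terminology in \S~\ref{sec:defs} and review the known links
between coherence and $L^2$-homology in \S~\ref{sec:review}. Closed
and rigid subgroups are studied in \S~\ref{sec:closed}, and
\S~\ref{sec:top} shows that the rigid ones carry the top homology.
This is used in \S~\ref{sec:abelian} to produce large abelian
subgroups, and \S~\ref{sec:apps} treats hyperbolic groups. The two
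main results are the following.

\begin{thm}\label{thm:main}
  Let $G$ be a finitely generated, coherent, virtually special group
  of rational cohomological dimension $d\geq 1$. Then either $G$
  contains $\Z^{d-1}$, or $d\geq 3$ and $G$ contains
  $\pi_1M\times\Z^{d-3}$ for some closed hyperbolic $3$-manifold $M$.
\end{thm}

\begin{thm}\label{thm:hyp}
  Let $G$ be a hyperbolic group which acts properly and cocompactly on
  a CAT$(0)$ cube complex. The following are equivalent.
  \begin{enumerate}
  \item $G$ is coherent.
  \item Every finitely generated subgroup of $G$ is hyperbolic.
  \item A finite index subgroup of $G$ embeds in a hyperbolic group
    $K\rtimes\Z$, where $K$ is the free product of a finitely
    generated free group and finitely many closed orientable surface
    groups.
  \end{enumerate}
  When they hold, $G$ has virtual cohomological dimension at most $3$,
  with equality if and only if $G$ contains a closed hyperbolic
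  $3$-manifold group.
\end{thm}

\section{Basic Definitions}\label{sec:defs}

This section sets up the groups, modules and actions that are used
throughout.

\begin{defn}[Special groups]
  We call a group \emph{special} if it embeds in a finitely generated
  right-angled Artin group. Finitely generated fundamental groups of
  special cube complexes have this property \cite{HW}, and cubulated
  hyperbolic groups have it virtually \cite{Agol13}. Special groups
  are torsion-free, bi-orderable \cite{DT} and RFRS in the sense of
  \cite{Agol08}. Two elements of a special group either commute or
  generate a free group \cite{Bau}, so its solvable subgroups are
  abelian.
\end{defn}

\begin{defn}[Modules and dimension]
  An \emph{$A$-module} is a left $\Q A$-module, viewed as a right
  module by inversion when necessary. We write $I_A$ for the
  augmentation ideal and $\otimes_A$ for $\otimes_{\Q A}$. A tensor
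  product without a subscript is over $\Q$ and carries the diagonal
  action. The \emph{dimension} $\dim A$ is the largest $j$ such that
  $H_j(A;V)\neq0$ for some $A$-module $V$. It does not increase on
  passing to a subgroup, it is unchanged if the subgroup has finite
  index, and it equals $\cd_\Q A$ when $A$ is of type $FP(\Q)$. If
  $\dim A\leq k$, then $H_k(A;-)$ preserves injections.
\end{defn}

\begin{defn}[The division ring]\label{def:D}
  For a special group $A$, let $\D_A\supset\Q A$ be its Linnell
  division ring, so that $b_j^{(2)}(A)=\dim_{\D_A}H_j(A;\D_A)$. We use
  the following standard properties; see \cite[\S 2.3]{JL} and
  \cite[Chapter~10]{Luck}.
  \begin{enumerate}
  \item If $B\leq A$ then $\D_B\subset\D_A$. If $B$ has finite index
    then $\D_A=\D_B\otimes_B\Q A$.
  \item If $B\lhd A$ and $A/B$ is cyclic or finite, then
    $\D_B\otimes_B\Q A$ is a subring of $\D_A$, and $\D_A$ is its Ore
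    ring of fractions. When $A/B\cong\Z$ is generated by the image of
    $t$, this subring is a skew Laurent polynomial ring
    $\D_B[t^{\pm1}]$, and $\D_A$ embeds in each of the skew Laurent
    series rings $\D_B((t))$ and $\D_B((t^{-1}))$.
  \item For any bi-ordering of $A$, the ring $\D_A$ embeds in the
    Malcev--Neumann ring $\Q((A))$ of series with well-ordered support.
  \item Automorphisms of $A$ extend to $\D_A$, as does the
    anti-automorphism $g\mapsto g^{-1}$.
  \end{enumerate}
  A left vector space over $\D_A$ will be called an \emph{$A$-space}.
  An $A$-module $M$ is \emph{torsion-free} if it embeds in an
  $A$-space, or equivalently if $M\to\D_A\otimes_AM$ is injective.
\end{defn}

\begin{defn}[Affine actions]\label{def:affine}
  An \emph{affine action} of $A$ is an action on an $A$-space $W$ of
  the form $g*x=gx+c(g)$, where $c\colon A\to W$ is a derivation. The
  stabilizer of $x$ is denoted $A_x$. The \emph{universal} affine
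  action is the one on
  \[U_A=\D_A\otimes_AI_A\qquad\text{with}\qquad c(g)=1\otimes(g-1).\]
  It maps equivariantly to every other affine action.
\end{defn}

\begin{rem}[Fixed points]\label{rem:fixed}
  If $g\neq1$, then every nonzero polynomial in $g$ is invertible in
  $\D_A$. Consequently $g$ fixes exactly one point in any affine
  action, and multiplication by $g$ preserves no nonzero
  finite-dimensional $\Q$-subspace of an $A$-space.
\end{rem}

\begin{defn}[Closed and rigid subgroups]
  A subgroup of $A$ is \emph{closed} in $A$ if it is the stabilizer of
  a point in some affine action of $A$. Closed subgroups are malnormal
  by Remark~\ref{rem:fixed}, and a closed subgroup of $A$ meets any
  $B\leq A$ in a closed subgroup of $B$. A nontrivial special group
  $R$ is \emph{rigid} if $b_1^{(2)}(R)=0$. In that case the natural
  map $U_R\to\D_R$ is an isomorphism, so $R$ fixes the point $-1$, and
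  therefore fixes a point in every affine action. We write $\Rig(A)$
  for the set of maximal rigid subgroups of $A$.
\end{defn}

\section{Coherence and $L^2$-homology}\label{sec:review}

Our starting point is the work of Fisher, Linton and S\'anchez-Peralta
\cite{FLS}, who showed that coherence forces the higher $L^2$-Betti
numbers of a special group to vanish. In this section we state what we
need from their article and from the work around it.

\begin{defn}[Thin groups]
  A special group $A$ is \emph{thin} if it has a series
  $A_0\lhd A_1\lhd\dots\lhd A_n=A$ in which $A_0$ is free, possibly of
  infinite rank, and each $A_{i+1}/A_i$ is cyclic or finite. Subgroups
  of thin groups are thin.
\end{defn}

\begin{thm}[{\cite[Corollary~1.4 and Remark~A.8]{FLS}}]\label{thm:fls}
  A finitely generated coherent special group is thin, and all of its
  finitely generated subgroups are of type $FP(\Q)$.
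\end{thm}

This theorem puts no bound on the length of the series. In dimension
two much more is known.

\begin{thm}[Dimension two]\label{thm:two}
  Let $A$ be a finitely generated special group with $\cd_\Q A\leq2$.
  Then $A$ is coherent if and only if $b_2^{(2)}(A)=0$, and in that
  case the following hold.
  \begin{enumerate}
  \item Finitely generated $\Q A$-submodules of $\D_A^n$ are finitely
    presented.
  \item A finite index subgroup of $A$ is hyperbolic relative to
    finitely many rigid subgroups.
  \item If $A$ does not contain $\Z^2$, then $A$ is hyperbolic.
  \end{enumerate}
\end{thm}

The equivalence and (1) are contained in \cite[Corollary~1.6]{FLS},
which also says that $A$ is virtually free-by-cyclic. Linton proves
that a finitely generated mapping torus of a free group is hyperbolic
relative to finitely many mapping tori of finitely generated free
groups \cite{Linton}. The latter are rigid \cite[Theorem~1.39]{Luck},
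which gives (2). They are hyperbolic unless they contain some
$BS(1,n)$ \cite{Mut}, which gives (3).

We also need Kielak's theorem on Novikov rings. For
$\psi\colon G\to\Z$, let $\widehat{\Q G}^{\psi}$ be the ring of formal
sums $\sum a_gg$ which, for each $r$, have only finitely many nonzero
terms with $\psi(g)\leq r$.

\begin{thm}[{\cite[Theorem~5.2]{Kielak}}]\label{thm:kielak}
  Let $G$ be a finitely generated special group, and let $C$ be a
  finite complex of finitely generated free $\Q G$-modules such that
  $\D_G\otimes_GC$ is acyclic. Then there are a finite index subgroup
  $G'$ and a homomorphism $\psi\colon G'\to\Z$ such that
  $\widehat{\Q G'}^{\pm\psi}\otimes_{G'}C$ is acyclic for both signs.
\end{thm}

Thinness will be used only through the next lemma.

\begin{lem}[Vanishing]\label{lem:vanish}
  Let $A$ be thin.
  \begin{enumerate}
  \item If $W$ is an $A$-space and $V$ is any $A$-module, then
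    $H_j(A;V\otimes W)=0$ for $j\geq2$. In particular
    $b_j^{(2)}(A)=0$ for $j\geq 2$.
  \item If $M$ is torsion-free, then $\Tor_1^{\Q A}(\D_A,M)=0$.
  \end{enumerate}
\end{lem}

\begin{proof}
  We claim that $\Tor_j^{\Q A}(\D_A,V)=0$ whenever $j\geq2$, and also
  when $j=1$ and $V$ is an $A$-space. If $A$ is free, then $\Q A$ is
  hereditary and $\D_A$ is a universal localization of it
  \cite{Lewin,Cohn}, so the claim holds \cite[Chapter~4]{Sch}. Suppose
  that it holds for $B\lhd A$ and that $A/B$ is cyclic or finite. Since
  $\D_A$ is flat over $S=\D_B\otimes_B\Q A$, we have
  \[\Tor_j^{\Q A}(\D_A,V)=\D_A\otimes_S\Tor_j^{\Q A}(S,V)
    =\D_A\otimes_S\Tor_j^{\Q B}(\D_B,V).\]
  Every $A$-space is a $B$-space, so the claim follows by induction.

  Now $H_j(A;V\otimes W)=\Tor_j^{\Q A}(W,V)$, and as a right module
  $W$ is a sum of copies of $\D_A$. This proves (1). For (2), embed
  $M$ in an $A$-space $W$. Then $\Tor_1(\D_A,M)$ lies between
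  $\Tor_2(\D_A,W/M)=0$ and $\Tor_1(\D_A,W)=0$ in the long exact
  sequence.
\end{proof}

\section{Closed subgroups}\label{sec:closed}

In this section we identify the maximal rigid subgroups of a thin
group with points of its universal affine action. The use of such
actions to study subgroups with vanishing first $L^2$-Betti number
goes back to Peterson and Thom \cite{PT}. The first two lemmas adapt
the argument by which Jaikin-Zapirain proved that free groups are
$L^2$-subgroup rigid \cite{Jaikin}.

\begin{lem}[Tensor products]\label{lem:tensor}
  Let $A$ be special. If $M$ is a torsion-free $A$-module and $V$ is
  any $A$-module, then $M\otimes V$ is torsion-free.
\end{lem}

\begin{proof}
  It suffices to treat $M=\Q((A))$. Let $W$ be the set of series
  $\sum g\otimes v_g$ with $v_g\in V$ and well-ordered support. It is
  a vector space over $\Q((A))$ under multiplication on the first
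  factor, so it is an $A$-space. The map $M\otimes V\to W$ given by
  \[\Big(\sum m_gg\Big)\otimes v\ \longmapsto\ \sum g\otimes m_gg^{-1}v\]
  is equivariant. It is injective, as one sees by expanding in a basis
  of $V$ and comparing the coefficients of each $g$.
\end{proof}

For an $A$-set $\Omega$, let $\Delta(\Omega)$ be the kernel of the
augmentation $\Q\Omega\to\Q$.

\begin{lem}[Orbits]\label{lem:orbits}
  Let $A$ be thin, and let $\Omega$ be an invariant subset in an
  affine action of $A$. Then $\Delta(\Omega)$ is torsion-free.
\end{lem}

\begin{proof}
  Write $\Delta=\Delta(\Omega)$, and let $L$ and $\Delta'$ be the
  kernel and image of $\Delta\to\D_A\otimes_A\Delta$. Since $\Delta'$
  is torsion-free, Lemma~\ref{lem:vanish} shows that
  $\D_A\otimes_AL\to\D_A\otimes_A\Delta$ is injective. This map is
  zero by the definition of $L$. Thus $\D_A\otimes_AL=0$, and every
  homomorphism from $L$ to a torsion-free module vanishes.

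  Let $E=\Q\Omega/L$, and let $\epsilon\colon E\to\Q$ be the
  augmentation, whose kernel is $\Delta'$. The map
  $\omega\mapsto\bar\omega\otimes\bar\omega$ sends $L$ into the kernel
  of $\epsilon\otimes\epsilon$. This kernel has a submodule
  $\Delta'\otimes E$ with quotient $\Delta'$. Both are torsion-free by
  Lemma~\ref{lem:tensor}, so $L$ is sent to zero. Hence $E$ is a
  coalgebra in which every $\bar\omega$ is grouplike.

  If $W$ is the $A$-space containing $\Omega$, then taking linear
  combinations in $W$ defines a homomorphism $\Delta\to W$, which must
  kill $L$. The elements $\bar\omega$ are therefore distinct. Distinct
  grouplike elements are linearly independent, so $L=0$.
\end{proof}

\begin{lem}[Maximal rigid subgroups]\label{lem:rigid}
  Let $A$ be thin.
  \begin{enumerate}
  \item The maximal rigid subgroups of $A$ are the nontrivial
    stabilizers $A_x$ with $x\in U_A$. Every rigid subgroup lies in
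    one of them, distinct ones intersect trivially, and each is its
    own normalizer.
  \item If $N$ is closed in $A$, then $\Rig(N)$ consists of the
    members of $\Rig(A)$ which lie in $N$, and the other members meet
    $N$ trivially.
  \end{enumerate}
\end{lem}

\begin{proof}
  Let $R=A_x$ be nontrivial. By Lemmas~\ref{lem:orbits}
  and~\ref{lem:vanish} we have $\Tor_1(\D_A,\Delta(A/R))=0$, so
  $H_1(R;\D_A)\to H_1(A;\D_A)\subset U_A$ is injective. On the other
  hand $c(g)=(1-g)x$ for $g\in R$. Thus $\D_A\otimes_RI_R\to U_A$
  factors through the map $\D_A\otimes_RI_R\to\D_A$, whose kernel is
  $H_1(R;\D_A)$. It follows that $H_1(R;\D_A)=0$, so $R$ is rigid.
  Every rigid subgroup fixes a point of $U_A$, and the rest of (1)
  follows from Remark~\ref{rem:fixed}.

  For (2), let $N$ be the stabilizer of $y\in W$ and let
  $f\colon U_A\to W$ be equivariant. If a nontrivial element lies in
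  $N\cap A_x$, then it fixes both $y$ and $f(x)$. Hence $f(x)=y$ and
  $A_x\leq N$. Now apply (1).
\end{proof}

From now on we identify $\Rig(A)$ with the set of points of $U_A$
whose stabilizer is nontrivial.

\begin{lem}[Finite generation]\label{lem:fg}
  Let $A$ be a finitely generated coherent special group with
  $\dim A\leq2$. Then closed subgroups of $A$ are finitely generated.
\end{lem}

\begin{proof}
  Let $N$ be closed. The module $\Delta(A/N)=I_A/\Q A\,I_N$ is
  finitely generated and torsion-free, so it is finitely presented by
  Theorem~\ref{thm:two}. The left ideal $\Q A\,I_N$ is therefore
  finitely generated, and hence so is $N$.
\end{proof}

\section{Top-dimensional homology}\label{sec:top}

Throughout this section and the next, $G$ is a finitely generated
coherent special group. We now show that, in dimensions three and
higher, the top homology of a finitely generated subgroup splits as a
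sum over its maximal rigid subgroups. The idea is that
Lemma~\ref{lem:vanish} turns the affine coordinates on $U_A$ into
commuting operators on the top cohomology of $A$. The joint spectrum
of these operators turns out to lie in $\Rig(A)$.

\begin{thm}[Localization]\label{thm:local}
  Let $A\leq G$ be finitely generated with $\dim A\leq k$, where
  $k\geq3$. For every $A$-module $V$, the augmentation induces an
  isomorphism
  \[H_k(A;V\otimes\Q\Rig(A))\longrightarrow H_k(A;V).\]
\end{thm}

\begin{proof}
  We may assume $\dim A=k$. By Lemma~\ref{lem:orbits} the module
  $\Delta=\Delta(\Rig(A))$ embeds in an $A$-space $W$. Thus
  $H_k(A;V\otimes\Delta)$ embeds in $H_k(A;V\otimes W)=0$, and our map
  is injective.

  Let $\Theta=H^k(A;\Q A)$. Since $A$ has a finite projective
  resolution of length $k$, the module $\Theta$ is finitely generated
  and there is a natural isomorphism
  \begin{equation}\label{eq:rep}
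    H_k(A;V)\cong\Hom_A(\Theta,V).
  \end{equation}
  We will find a decomposition $\Theta=\bigoplus_{x\in\Rig(A)}\Theta_x$
  with $g\Theta_x=\Theta_{g*x}$. This proves surjectivity, because any
  $f\in\Hom_A(\Theta,V)$ then lifts to the homomorphism which sends
  $u\in\Theta_x$ to $f(u)\otimes x$.

  \smallskip\noindent\emph{Commuting operators.}
  Write $U=U_A$. Let $E=U\oplus\Q$ with the action
  $g(x,r)=(gx+rc(g),r)$, and let $\epsilon\colon E\to\Q$ be the
  projection. Then $\ker\epsilon=U$, and the action on
  $\epsilon^{-1}(1)$ is the universal affine action. As $k-1\geq2$,
  Lemma~\ref{lem:vanish} gives $H_{k-1}(A;\Theta\otimes U)=0$, so
  $H_k(A;\Theta\otimes E)\to H_k(A;\Theta)$ is onto. By \eqref{eq:rep}
  there is a homomorphism
  \[\mu\colon\Theta\to\Theta\otimes E
    \qquad\text{with}\qquad(1\otimes\epsilon)\mu=\mathrm{id}.\]
  Consider $\mu_2=(\mu\otimes1)\mu\colon\Theta\to\Theta\otimes
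  E\otimes E$, and let $\tau$ exchange the two copies of $E$. The
  difference $\mu_2-\tau\mu_2$ takes values in
  $\Theta\otimes\ker(\epsilon\otimes\epsilon)$. This module has a
  submodule $\Theta\otimes U\otimes E$ with quotient
  $\Theta\otimes U$. By \eqref{eq:rep} and Lemma~\ref{lem:vanish},
  neither receives a nonzero homomorphism from $\Theta$. Hence
  $\mu_2=\tau\mu_2$.

  Let $E^*$ be the full $\Q$-linear dual of $E$. We have just shown
  that the operators $(1\otimes\lambda)\mu$ with $\lambda\in E^*$
  commute. They make $\Theta$ a module over the commutative ring
  \[P=\Sym(E^*)/(\epsilon-1),\]
  compatibly with the actions of $A$ on $P$ and on $\Theta$. For each
  $u\in\Theta$ there is a finite-dimensional subspace $E_u\subset E$
  with $\mu(u)\in\Theta\otimes E_u$. The annihilator
  $E_u^\perp\subset E^*$ kills $u$. Therefore $Pu$ is a cyclic module
  over $\Sym(E_u^*)/(\epsilon-1)$, which is a finitely generated
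  $\Q$-algebra.

  \smallskip\noindent\emph{The support.}
  Since $\Theta$ is spanned by the translates of finitely many
  elements, the Krull dimension of $P/\fp$ is bounded as $\fp$ ranges
  over the primes in the support of $\Theta$. Let $e$ be its maximum,
  and let $\mathcal P$ be the set of primes in the support which
  attain it. A member of $\mathcal P$ in the support of $Pu$ is
  minimal in that support, so there are only finitely many for each
  $u$. Localization thus defines a homomorphism of $A$-modules
  \begin{equation}\label{eq:loc}
    \Theta\longrightarrow\bigoplus_{\fp\in\mathcal P}\Theta_\fp,
  \end{equation}
  all of whose components are nonzero.

  Every $\fp\in\mathcal P$ has nontrivial stabilizer in $A$.
  Otherwise the sum of the $\Theta_{g\fp}$ over $g\in A$ would be a
  free $\Q A$-module receiving a nonzero homomorphism from $\Theta$.
  This is impossible by \eqref{eq:rep}, since $H_k$ vanishes on free
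  modules.

  The set of $\lambda\in E^*$ whose image lies in $\fp$ is a subspace
  which contains some $E_u^\perp$. It is therefore equal to
  $E_\fp^\perp$ for a unique finite-dimensional subspace
  $E_\fp\subset E$, and $E_\fp\not\subset U$ because
  $\epsilon\notin\fp$. The stabilizer of $\fp$ preserves
  $E_\fp\cap U$, so $E_\fp\cap U=0$ by Remark~\ref{rem:fixed}. Thus
  $E_\fp$ is the line through a point $x\in\epsilon^{-1}(1)$, and
  $\fp$ is the maximal ideal given by evaluation at $x$. This point
  has nontrivial stabilizer, so it belongs to $\Rig(A)$.

  In particular $e=0$. Hence $\mathcal P$ is the whole support, every
  $Pu$ has finite length, and \eqref{eq:loc} is an isomorphism. This
  is the required decomposition.
\end{proof}

The subgroups to which we apply this will not be known to be finitely
generated. It is enough for them to be closed in a finitely generated
subgroup.

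\begin{cor}[Normalizers]\label{cor:normalizer}
  Let $H\leq G$ have dimension $k+m$, where $k\geq3$, and let $N$ be
  the kernel of a homomorphism $\varphi\colon H\to\Z^m$. Suppose that
  $N$ is a closed subgroup of some finitely generated $A\leq G$ with
  $\dim A\leq k$. Then there is an $R\in\Rig(N)$ whose normalizer in
  $H$ has dimension $k+m$.
\end{cor}

\begin{proof}
  Choose an $H$-module $V$ with $H_{k+m}(H;V)\neq0$. Applying
  Theorem~\ref{thm:local} to $\Q A\otimes_NV$ shows that
  $H_k(N;V\otimes\Q\Rig(A))\to H_k(N;V)$ is an isomorphism. By
  Lemma~\ref{lem:rigid}, the group $N$ acts freely on
  $\Rig(A)\setminus\Rig(N)$, so these points contribute nothing. Thus
  $V\otimes\Q\Rig(N)\to V$ induces an isomorphism on $H_k(N;-)$.

  This is a map of $H$-modules, where $H$ acts on $\Rig(N)$ by
  conjugation. Since $\dim N\leq k$ and $\dim\varphi(H)\leq m$, the
  Lyndon--Hochschild--Serre spectral sequence gives
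  $H_{k+m}(H;-)=H_m(\varphi(H);H_k(N;-))$. Therefore
  $H_{k+m}(H;V\otimes\Q\Rig(N))\neq0$. By Shapiro's lemma this is a
  direct sum of groups $H_{k+m}(N_H(R);V)$ with $R\in\Rig(N)$.
\end{proof}

\section{Large abelian subgroups}\label{sec:abelian}

In this section we prove Theorem~\ref{thm:main}. We alternate between
passing to the normalizer of a rigid subgroup and passing to the
kernel of a map to $\Z$, until a $2$-dimensional normal subgroup is
reached. The automorphisms of that subgroup are understood well enough
to finish the proof.

The following lemma supplies the maps to $\Z$. The drop in dimension
is the one found by Fisher \cite{Fisher}. The additional point is that
the part of a rigid subgroup lying in the kernel is confined to a
finitely generated subgroup.

\begin{lem}[Windows]\label{lem:window}
  Let $A\leq G$ be finitely generated with $\dim A\leq k$, where
  $k\geq2$, and let $R\in\Rig(A)$. There are a finite index subgroup
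  $G'\leq G$, a homomorphism $\psi\colon G'\to\Z$ which is nonzero on
  $A\cap G'$, and a finitely generated group $A^0$ such that
  \[R\cap\ker\psi\ \leq\ A^0\ \leq\ A\cap\ker\psi
    \qquad\text{and}\qquad\dim A^0\leq k-1.\]
\end{lem}

\begin{proof}
  Let $C_*$ be a resolution of $\Q$ by finitely generated free
  $\Q A$-modules with $C_1/\partial C_2=I_A$, and put
  $\bar C_*=\D_A\otimes_AC_*$. Write $R=A_x$ and lift $x\in U_A$ to
  $\tilde x\in\bar C_1$. Choose a linear map
  $h\colon\bar C_1\to\bar C_2$ with $\partial h\partial=\partial$.
  Since $b_k^{(2)}(A)=0$, we can also choose linear maps $h'$ and
  $h''$ with $\partial h'+h''\partial=\mathrm{id}$ on $\bar C_k$. Let
  $\Sigma\subset\D_A$ be the finite set consisting of the coordinates
  of $\tilde x$, the matrix entries of $h$, $h'$ and $h''$, and
  $(1-a)^{-1}$ for one nontrivial $a\in A$.

  \smallskip\noindent\emph{Choosing $\psi$.}
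  There is a square matrix $X$ over $\Q A$ which is invertible over
  $\D_A$ and whose inverse has every element of $\Sigma$ as an entry
  \cite[\S 7.1]{Cohn}. Apply Theorem~\ref{thm:kielak} to the two-term
  complex of $\Q G$-modules defined by $X$, obtaining $G'$ and $\psi$.
  Put $A'=A\cap G'$ and $\Lambda^\pm=\widehat{\Q A'}^{\pm\psi}$, and
  regard $X$ as a larger matrix over $\Q A'$. It is invertible over
  $\widehat{\Q G'}^{\pm\psi}$, because the complex it defines is a
  direct summand of the one in Theorem~\ref{thm:kielak}. Restricting
  supports to $A'$ shows that it is invertible over $\Lambda^\pm$.

  If $\psi$ vanished on $A'$, then $\Lambda^\pm=\Q A'$ and $1-a$ would
  be a unit of $\Q A$, which it is not. So $A'=N\rtimes\langle
  t\rangle$ with $N=A'\cap\ker\psi$ and $\psi(t)>0$. For each sign, the
  Laurent series ring $\D_N((t^{\pm1}))$ contains both $\D_{A'}$ and
  $\Lambda^\pm$, and the two inverses of $X$ agree there. Hence, with
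  respect to bases of $C_*$ over $\Q A'$, the coordinates of
  $\tilde x$ and the entries of $h$, $h'$ and $h''$ all lie in
  $\Lambda^\pm$.

  \smallskip\noindent\emph{The dimension of $N$.}
  The identity $\partial h'+h''\partial=\mathrm{id}$ now holds over
  $\Lambda^+$, so $H_k(A';-)$ vanishes on right $\Lambda^+$-modules.
  For any right $\Q N$-module $V$, the induced module
  $\bigoplus_iVt^i$ embeds in the right $\Lambda^+$-module of Laurent
  series with coefficients in $V$. Since $H_k(A';-)$ preserves
  injections, $H_k(N;V)=0$. Thus $\dim N\leq k-1$.

  \smallskip\noindent\emph{The window.}
  Let $g\in R\cap A'$, and let $p\in C_1$ be a lift of $g-1$. The
  chain $z=p-(1-g)\tilde x$ is a boundary in $\bar C_*$, so
  $z=\partial hz$. It is therefore a boundary over $\Lambda^\pm$.
  Hence there are elements $x^\pm\in\Lambda^\pm\otimes_{A'}I_A$,
  independent of $g$, such that
  \begin{equation}\label{eq:nov}
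    1\otimes(g-1)=(1-g)x^\pm\qquad\text{for all }g\in R\cap A'.
  \end{equation}

  As $A'$ is finitely presented, it is an HNN extension with stable
  letter $t$ whose base group $B$ and associated subgroups are
  finitely generated subgroups of $N$ \cite{BS}. Let $T$ be its
  Bass--Serre tree and let $v$ be the vertex fixed by $B$. The map
  $T\to N\backslash T\cong\mathbb R$ is a height function which we
  normalize so that $t^iv$ has height $i$. Let $\mathcal E$ be the
  module of $1$-chains of $T$. Completing it upwards or downwards
  gives a $\Lambda^\pm$-module $\mathcal E^\pm$.

  The derivation $g\mapsto[v,gv]$ defines a homomorphism
  $I_{A'}\to\mathcal E$. This extends to $I_A$, since $I_{A'}$ is a
  retract of $I_A$ as an $A'$-module. Pushing \eqref{eq:nov} forward
  gives $y^\pm\in\mathcal E^\pm$ with
  \[[v,gv]=(1-g)y^\pm\qquad\text{for all }g\in R\cap A'.\]
  Choose $n$ so that $y^+$ is supported at heights at least $-n$ and
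  $y^-$ at heights at most $n$. If $g\in R\cap N$, then $g$ preserves
  heights, so the geodesic $[v,gv]$ stays between heights $-n$ and
  $n$. This means that $g$ lies in the subgroup $A^0$ generated by the
  groups $t^iBt^{-i}$ with $|i|\leq n$. This subgroup is finitely
  generated and lies in $N$, so the proof is complete.
\end{proof}

\begin{prop}[Two-dimensional kernels]\label{prop:kernel}
  If $d=\dim G\geq2$, then there are subgroups $N\lhd H\leq G$ such
  that $N$ is finitely generated, $\dim N=2$ and $H/N\cong\Z^{d-2}$.
\end{prop}

\begin{proof}
  For $0\leq m\leq d-2$ we construct a subgroup $H$ of dimension $d$
  and a homomorphism $\varphi\colon H\to\Z^m$ whose kernel $N$ is
  closed in a finitely generated group $A\leq G$ with
  $\dim A\leq d-m$. When $m=0$ we take $H=N=A=G$.

  Suppose this has been done for some $m$ with $d-m\geq3$. Let
  $R\in\Rig(N)$ be given by Corollary~\ref{cor:normalizer}. By
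  Lemma~\ref{lem:rigid} we have $R\in\Rig(A)$ and $N_H(R)\cap N=R$.
  Apply Lemma~\ref{lem:window} to $A$ and $R$. The group
  $N_H(R)\cap G'$ has dimension $d$, and $(\varphi,\psi)$ maps it to
  $\Z^{m+1}$ with kernel $R\cap\ker\psi=R\cap A^0$. This kernel is
  closed in $A^0$ because $R$ is closed in $A$. This completes the
  inductive step.

  When $m=d-2$, Lemma~\ref{lem:fg} shows that $N$ is finitely
  generated. Finally $d=\dim H\leq\dim N+\dim\varphi(H)$, which forces
  $\dim N=2$ and $\varphi(H)\cong\Z^{d-2}$.
\end{proof}

It remains to understand these extensions. We repeatedly use the
following observation. Suppose that $H/N\cong\Z^m$, that $N_1\leq N$
is its own normalizer in $N$, and that the $N$-conjugacy class of
$N_1$ has a finite $H$-orbit. Then $N_H(N_1)/N_1\cong\Z^m$, so we may
replace $N\lhd H$ by $N_1\lhd N_H(N_1)$. If $N_1$ is infinite cyclic,
then this normalizer is solvable and special, and so it is $\Z^{m+1}$.

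\begin{lem}[Free kernels]\label{lem:free}
  Let $H$ be special, and let $F\lhd H$ be a nontrivial finitely
  generated free group with $H/F\cong\Z^j$. Then $H$ contains $\Z^j$.
\end{lem}

\begin{proof}
  We induct on the rank of $F$, the cyclic case being covered by the
  observation above. If a finite index subgroup of $H$ preserves the
  conjugacy class of a nontrivial proper free factor, we pass to its
  normalizer. Otherwise the image of $H$ in $\Out(F)$ contains a fully
  irreducible element \cite{HM}. This image is abelian, and hence
  virtually cyclic \cite{BFH}. The centralizer of $F$ in $H$ is then
  free abelian of rank $j-1$, and together with a nontrivial element
  of $F$ it generates $\Z^j$.
\end{proof}

\begin{lem}[One-ended kernels]\label{lem:oneended}
  Let $H$ be special, and let $N\lhd H$ be a one-ended hyperbolic
  group with $H/N\cong\Z^m$. Then either $H$ contains $\Z^{m+1}$, or
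  $m\geq1$, $N$ is a closed surface group, and $H$ contains
  $\pi_1M\times\Z^{m-1}$ for a closed hyperbolic $3$-manifold $M$.
\end{lem}

\begin{proof}
  Maximal cyclic subgroups of $N$ are self-normalizing. So if the
  conjugacy class of one of them has a finite $H$-orbit, then $H$
  contains $\Z^{m+1}$. Assume that there is no such subgroup. Then
  $m\geq1$ and $\Out(N)$ is infinite, so $N$ splits over $\Z$
  \cite{Paulin,BF95}. If $N$ were not a closed surface group, the edge
  groups of its canonical splitting \cite{Bow} would give such a
  subgroup.

  Thus $N$ is a closed surface group. After passing to finite index
  subgroups, the surface is orientable and $H$ preserves its
  orientation. No curve has a finite orbit, so some $t\in H$ acts as a
  pseudo-Anosov map, and the abelian image of $H$ in $\Out(N)$ is
  virtually cyclic \cite{Ivanov}. The centralizer $Z$ of $N$ in $H$ is
  therefore $\Z^{m-1}$. It is central because $[Z,H]\leq Z\cap N=1$.
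  By Thurston's theorem \cite{Otal}, $\langle N,t\rangle=\pi_1M$ for a
  closed hyperbolic $3$-manifold $M$. This group has trivial center,
  so $\langle N,t,Z\rangle=\pi_1M\times Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  We may assume that $G$ is special and that $d\geq3$. Put $m=d-2$ and
  let $N\lhd H$ be as in Proposition~\ref{prop:kernel}.

  Suppose first that $N$ does not contain $\Z^2$. Then $N$ is
  hyperbolic by Theorem~\ref{thm:two}. It is not free, so its Grushko
  decomposition has a one-ended factor. There are finitely many
  conjugacy classes of such factors, and each is self-normalizing. We
  pass to the normalizer of one of them and apply
  Lemma~\ref{lem:oneended}.

  Now suppose that $N$ contains $\Z^2$. Let $P_1,\dots,P_l$ be the
  rigid subgroups in Theorem~\ref{thm:two}(2). Every $\Z^2\leq N$ is
  virtually conjugate into some $P_i$. By Lemma~\ref{lem:rigid}, a
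  maximal rigid subgroup which contains a copy of $\Z^2$ therefore
  contains a conjugate of some $P_i$, and is determined by that
  conjugate. So these subgroups fall into finitely many conjugacy
  classes, which are permuted by $H$. There is at least one, say $R$,
  since $\Z^2$ is rigid. We have $N_H(R)/R\cong\Z^m$, and $R$ is
  finitely generated by Lemma~\ref{lem:fg}.

  Apply Lemma~\ref{lem:window} with $A=R$ and $k=2$. It shows that
  $F=R\cap\ker\psi$ is finitely generated and has dimension at most
  one. Thus $F$ is free \cite{Dun}, and it is nontrivial because $R$
  contains $\Z^2$. The quotient $(N_H(R)\cap G')/F$ embeds in
  $\Z^m\times\Z$, and it has rank $m+1$ because $\psi$ is nonzero on
  $R\cap G'$. By Lemma~\ref{lem:free}, $G$ contains
  $\Z^{m+1}=\Z^{d-1}$.
\end{proof}

\begin{rem}[Sharpness]
  The group $\pi_1M\times\Z^{d-3}$ is coherent and virtually special,
  has dimension $d$, and does not contain $\Z^{d-1}$. So the second
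  alternative is needed for every $d\geq3$. The product of a closed
  hyperbolic surface group with $\Z^{d-2}$ shows that $\Z^{d-1}$
  cannot be replaced by $\Z^d$ in the first. Some hypothesis beyond
  coherence is also needed, since the $5$-dimensional integer
  Heisenberg group is coherent and contains neither subgroup.
\end{rem}

\section{Applications to hyperbolic groups}\label{sec:apps}

We close by proving Theorem~\ref{thm:hyp} and recording some
consequences. The argument uses an embedding theorem of Kielak and
Linton.

\begin{thm}[{\cite[Theorem~1.11 and its proof]{KL}}]\label{thm:kl}
  Let $G$ be hyperbolic and virtually compact special, with
  $\cd_\Q G=d\geq2$ and $b_j^{(2)}(G)=0$ for all $j\geq2$. Then a
  finite index subgroup of $G$ embeds in a hyperbolic special group
  $\hat G=K\rtimes\Z$, where $K$ is of type $FP(\Q)$ and
  $\cd_\Q K=d-1$. Moreover, $\hat G$ has finite index in an HNN
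  extension of a finite index subgroup of $G$ along free subgroups.
\end{thm}

\subsection{From coherence to mapping tori}

\begin{prop}\label{prop:embed}
  A coherent cubulated hyperbolic group satisfies condition (3) of
  Theorem~\ref{thm:hyp}.
\end{prop}

\begin{proof}
  By \cite{Agol13} we may assume that $G$ is compact special. It does
  not contain $\Z^2$, so $d=\cd_\Q G\leq3$ by Theorem~\ref{thm:main}.
  If $d\leq1$, then $G$ is free and embeds in the group of any closed
  fibered hyperbolic $3$-manifold. Otherwise Theorem~\ref{thm:fls} and
  Lemma~\ref{lem:vanish} allow us to apply Theorem~\ref{thm:kl}. We
  obtain $\hat G=K\rtimes\langle t\rangle$ with $\cd_\Q K\leq2$. It
  acts on a tree whose edge stabilizers are free and whose vertex
  stabilizers embed in $G$.

  We claim that $b_2^{(2)}(K)=0$. Let
  $S=\D_K\otimes_K\Q\hat G=\D_K[t^{\pm1}]$. Then
  $H_2(\hat G;S)=H_2(K;\D_K)$ is a left $S$-module of finite dimension
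  over $\D_K$. For a vertex stabilizer $B$, Mackey's formula expresses
  $H_2(B;S)$ as a sum of groups $H_2(B'\cap K;\D_K)$ with $B'$
  conjugate to $B$. These vanish because $B'\cap K$ is thin. By the
  Mayer--Vietoris sequence, $H_2(\hat G;S)$ embeds in a sum of modules
  $H_1(C;S)$ with $C$ free, and hence in a free $S$-module. A nonzero
  submodule of a free $S$-module has infinite dimension over $\D_K$.
  This proves the claim.

  By Theorem~\ref{thm:two}, $K$ is hyperbolic. Applying
  Lemma~\ref{lem:oneended} to the normalizers of the one-ended Grushko
  factors of $K$ shows that they are closed surface groups, since
  $\hat G$ does not contain $\Z^2$. Replacing $K$ by a characteristic
  subgroup of finite index makes the surfaces orientable.
\end{proof}

\subsection{From mapping tori to coherence}

The next proof follows the plan of Feighn and Handel \cite{FH}, with
closed subgroups in the role of free factors.

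\begin{prop}\label{prop:lochyp}
  Let $K$ be the free product of a finitely generated free group and
  finitely many closed orientable surface groups. If $K\rtimes\Z$ is
  hyperbolic, then so are all of its finitely generated subgroups.
\end{prop}

\begin{proof}
  The group $K$ is special and locally quasiconvex. It is thin, since
  a map to $\Z$ which is nonzero on each surface factor has free
  kernel. Every subgroup of $K$ is a free product of a free group and
  closed surface groups, so it is finitely generated whenever its
  first $L^2$-Betti number is finite.

  Let $H\leq K\rtimes\Z$ be finitely generated. We may assume that
  $H\not\leq K$. Then $H=N\rtimes\langle t\rangle$ with $N=H\cap K$,
  and $H$ is generated by $t$ and a finite set $Y\subset N$.
  Conjugation by $t$ acts semilinearly on $U_N$, with
  $t\,c(g)=c(tgt^{-1})$.

  Let $W_n\subset U_N$ be the $\D_N$-span of the sets $t^ic(Y)$ with
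  $0\leq i\leq n$. Since $W_{n+1}/W_n$ is a quotient of
  $tW_n/tW_{n-1}$, its dimension is eventually a constant $\rho$. Take
  $V=W_n$ with $n$ large, and put $V_i=t^iV$ and $V_i'=V_i+V_{i+1}$.
  Then $V_p+\dots+V_q$ has dimension $\dim V+(q-p)\rho$ for all
  $p\leq q$. Counting dimensions gives
  \begin{equation}\label{eq:meet}
    V_q'\cap(V_p'+\dots+V_{q-1}')=V_q\qquad\text{for }p<q.
  \end{equation}

  Define
  \[C_i=\{g\in N: c(g)\in V_i\}\qquad\text{and}\qquad
    B_i=\{g\in N: c(g)\in V_i'\}.\]
  These subgroups are closed in $N$, being the stabilizers of $0$ in
  $U_N/V_i$ and $U_N/V_i'$. For $L\leq N$ write $J(L)=\Q N\,I_L$. By
  Lemma~\ref{lem:orbits}, $I_N/J(C_i)$ is torsion-free, and since
  $V_i$ is spanned by $c(C_i)$ it embeds in $U_N/V_i$. Thus $J(C_i)$
  is the full preimage of $V_i$ in $I_N$. By Lemma~\ref{lem:vanish} we
  also have $\D_N\otimes_NJ(C_i)\cong V_i$, so $b_1^{(2)}(C_i)$ is
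  finite and $C_i$ is finitely generated. The same statements hold for
  $B_i$ and $V_i'$.

  Let $\bar N$ be the amalgam of the groups $B_i$, for $i\in\Z$, along
  the subgroups $C_i\leq B_{i-1}\cap B_i$. It maps onto $N$, and the
  kernel $P$ is free because it acts freely on the Bass--Serre tree.
  There is an exact sequence
  \[0\to H_1(P;\Q)\to\Q N\otimes_{\bar N}I_{\bar N}\to I_N\to0,\]
  whose middle term is the amalgam of the modules $J(B_i)$ along the
  submodules $J(C_i)$. Suppose that $b_p+\dots+b_q=0$ in $I_N$, with
  $b_i\in J(B_i)$ and $p<q$. By \eqref{eq:meet} the image of $b_q$ lies
  in $V_q$. So $b_q\in J(C_q)$, and it can be absorbed into $b_{q-1}$.
  By induction the sum is zero in the amalgam. Hence $H_1(P;\Q)=0$ and
  $P$ is trivial.

  It follows that $H$ is the HNN extension of $B_0$ in which $t$
  conjugates $C_0$ to $C_1$. These three groups are quasiconvex in
  $K$, and $C_0$ and $C_1$ are malnormal in $B_0$ because they are
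  closed. By malnormality, an essential annulus in the sense of
  \cite{BF92} crosses all of its edges in the same direction. It is
  therefore also an annulus for $K\rtimes\langle t\rangle$, and the
  lengths measured in the two groups agree up to a fixed
  multiplicative constant. Since $K\rtimes\langle t\rangle$ is
  hyperbolic, its annuli flare \cite{Ger}, and by iteration they do so
  with arbitrarily large expansion factor. So the annuli of $H$ flare,
  and $H$ is hyperbolic by the combination theorem \cite{BF92}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
  Proposition~\ref{prop:embed} shows that (1) implies (3), and
  Proposition~\ref{prop:lochyp} shows that (3) implies (2). Hyperbolic
  groups are finitely presented, so (2) implies (1).

  By (3), the virtual cohomological dimension of $G$ is at most $3$.
  If $\cd_\Q G\leq2$, then $G$ is virtually free-by-cyclic
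  \cite[Corollary~1.6]{FLS}, so that dimension is at most $2$. If
  $\cd_\Q G=3$, then $G$ contains a closed hyperbolic $3$-manifold
  group by Theorem~\ref{thm:main}. Conversely, such a subgroup forces
  $\cd_\Q G\geq3$.
\end{proof}

\subsection{Incoherent groups}

Read in the other direction, these results prove incoherence from
dimension alone.

\begin{cor}\label{cor:incoherent}
  The following groups are incoherent.
  \begin{enumerate}
  \item Cubulated hyperbolic groups of virtual cohomological dimension
    at least $4$, such as the hyperbolic Coxeter groups of that
    dimension.
  \item Finitely generated virtually special groups $G$ with
    $\cd_\Q G\geq3$ which contain neither $\Z^2$ nor a closed
    hyperbolic $3$-manifold group.
  \item Virtually special fundamental groups of closed aspherical
    $n$-manifolds which do not contain $\Z^{n-2}$. In particular, this
    includes closed negatively curved manifolds of dimension at least
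    $4$ with virtually special fundamental group.
  \end{enumerate}
\end{cor}

\begin{proof}
  The first statement is part of Theorem~\ref{thm:hyp}, since
  hyperbolic Coxeter groups are cubulated \cite{NR}. The other two
  follow from Theorem~\ref{thm:main}, as $\pi_1M\times\Z^{d-3}$
  contains $\Z^{d-2}$.
\end{proof}

Specialness is essential to these arguments. They do not decide whether
a hyperbolic group which is not cubulated can be coherent and have
dimension greater than three.

\end{document}
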